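\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\CU}{\mathcal U}
\newcommand{\CB}{\mathcal B}
\newcommand{\CS}{\mathcal S}
\newcommand{\GD}{\mathfrak D}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Limit-periodic Schr\"odinger operators]{Bethe-Sommerfeld Conjecture and Purely Absolutely Continuous Spectrum of Multi-dimensional Limit-periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

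\begin{abstract}
Let $V$ be a real limit-periodic function on $\R^d$, $d\ge2$, whose periodic approximations converge at the rate $\exp(-q^\eta)$, where $q$ is the next period and $\eta>2d$. We show that the spectrum of $-\Delta+V$ is purely absolutely continuous. If $V$ is smooth, the spectrum also contains a semi-axis, and every energy on it carries a solution uniformly close to a plane wave. No smallness or genericity is assumed. The semi-axis is obtained by a multi-scale analysis along isoenergetic surfaces in the momentum space.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the operator
\begin{equation}
H:=-\Delta+V
\end{equation}
in $L^2(\R^d)$, $d\ge2$, where $V$ is a uniform limit of periodic functions of growing period. Fix a lattice $\CL\subset\R^d$ of full rank, and call a function \emph{$q$-periodic} if it is invariant under translations by $q\CL$. Let $q_1<q_2<\dots$ be positive integers, each dividing the next. We assume that $V$ is real and bounded, and that there are real $q_n$-periodic functions $U_n$ with
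\begin{equation}\label{rate}
\|V-U_n\|_\infty\le C\exp(-q_{n+1}^{\eta}),\qquad \eta>2d.
\end{equation}
The standard example is $V=\sum_nW_n$, where $W_n$ is $2^n$-periodic and $\|W_n\|_\infty\le C\exp(-2^{\eta n})$. Any decreasing sequence of period lattices fits this setting if $q_n$ is taken to be the index of the $n$-th lattice in $\CL$. We prove two theorems.

\begin{thm}\label{main1}
Suppose that $V$ satisfies \eqref{rate} and has bounded derivatives of all orders. Then the spectrum of $H$ contains a semi-axis $[\la_*,+\infty)$. Moreover, for each $\la\ge\la_*$ the equation $-\Delta u+Vu=\la u$ has a solution
\[
u(x)=e^{ik\cdot x}(1+w(x)),\qquad k\in\R^d,
\]
where $w$ is limit-periodic and $\|w\|_\infty\le\la^{-1/3}$.
\end{thm}

\begin{thm}\label{main2}
Suppose that $V\in L^\infty(\R^d)$ satisfies \eqref{rate}. Then the whole spectrum of $H$ is purely absolutely continuous.
\end{thm}

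In dimension one, rapidly approximated limit-periodic potentials are well understood. Their spectrum is purely absolutely continuous and is typically a Cantor set \cite{AS,PT}; see the survey \cite{DF}. For periodic potentials in any dimension, absolute continuity is due to Thomas \cite{Th}. The Bethe-Sommerfeld conjecture, which asserts that the spectrum contains a semi-axis when $d\ge2$, is also settled for smooth periodic potentials \cite{Par,Vel}. Neither property passes to uniform limits. Indeed, Damanik, Fillman and Gorodetski \cite{DFG} constructed limit-periodic potentials in every dimension whose spectrum is a Cantor set of measure zero.

The closest earlier result is that of Karpeshina and Lee \cite{KL}. They consider $d=2$ and series of trigonometric polynomials with doubling periods that satisfy \eqref{rate} with a large $\eta$. They prove that the spectrum contains a semi-axis and has an absolutely continuous branch there, formed by solutions close to plane waves. Their proof follows the poles of resolvents in one complex angle and is two-dimensional. It does not exclude singular spectrum, even at high energies. Skriganov and Sobolev \cite{SS} obtained a semi-axis for $2\le d\le4$ when the potential is periodic in one direction. For discrete operators on $\Z^d$, Kr\"uger \cite{Kr} proved pure absolute continuity under sufficiently fast approximation, using estimates on the simplicity of Bloch eigenvalues. Recent work on spectral gaps in several dimensions, such as \cite{HLQZ,KaPS}, concerns other classes of operators. To our knowledge, Theorem \ref{main1} is new for $d\ge3$, and Theorem \ref{main2} is new for all $d\ge2$.

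The method behind Theorem \ref{main1} comes from the paper of Karpeshina, Parnovski and Shterenberg \cite{KPS} on quasi-periodic potentials with generic frequencies. One fixes the energy $\la=\rho^2$ and follows a single plane wave through larger and larger parts of the momentum space, on a nested sequence of patches of the isoenergetic surface. Let $H_j(k)$ be the Bloch fibres of the $j$-th periodic approximation. We want to achieve the following.

\smallskip
{\bf Aim.} For every $j$, find a patch of a surface on which $\la$ is a well-isolated simple eigenvalue of $H_j(k)$.
\smallskip

When the period grows, $H_j(k)$ becomes coupled to its translates $H_j(k+\theta)$. Each step therefore consists of two tasks.

Task 1. Find a smaller patch on which none of these translates has spectrum near $\la$, and continue the eigenvalue there.

Task 2. Show that on the new patch \emph{every} translate of $H_{j+1}$, not only those needed at the next step, is non-resonant at most points.

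As in \cite{KPS}, Task 2 is performed by Cartan's lemma, with the required initial point supplied by the previous step. We also take from \cite{KPS} the separate treatment of very short translations, and the use of clusters and monotonicity at the start.

One part of \cite{KPS} does not transfer. There the resonances at later steps are kept apart by discarding some frequency vectors. Here there are no frequencies to discard, and the perturbation may couple all the new fibres to each other with equal strength. We therefore allow all modes of momentum at most $2\rho$ to be resonant. For period $Q$, this costs a factor $(\rho Q)^d$ in the exponent of Cartan's lemma. The cost is paid twice at each step, which explains the condition $\eta>2d$. It is affordable only when $Q$ is a high power of $\rho$, so the first step has to jump from period $\log\rho$ to such a period at once.

Theorem \ref{main2} concerns all states, so it is not enough to follow one eigenvalue. We apply Cartan's lemma along lines in the momentum space, with the initial point supplied by Thomas's complex quasi-momentum. Combined with B\'ezout's theorem, this bounds the $L^1$ modulus of continuity of the spectral density of a periodic operator in terms of its period. The bound is strong enough to survive the limit, and multiple eigenvalues cause no difficulty.

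The paper is arranged as follows. Section \ref{s2} fixes notation and parameters. Section \ref{s3} constructs the first patch, and Section \ref{s4} estimates the resonant sets on it. The induction is carried out in Section \ref{s5}, and Section \ref{s6} completes the proof of Theorem \ref{main1}. Theorem \ref{main2} is proved in Section \ref{s7}, which is independent of Sections \ref{s3}--\ref{s6}. Three general lemmas and an index of notation are placed in Section \ref{s8}.

We do not claim that the exponent $2d$ is optimal. The proof of Theorem \ref{main1} uses only finitely many derivatives of $V$, their number depending on $d$ and $\eta$.

\section{Notation and general conventions}\label{s2}

The letters $C,c$ denote positive constants that may change from line to line. They depend on $d,\CL,\eta,V$, but never on $\rho$, on the period, or on the step of the induction. By $v$ we denote a common bound for the $L^\infty$ norms of all potentials that occur. For $k\in\C^d$ we put $k^2:=\sum k_i^2$ and write $k=(k',k_d)$ with $k'\in\C^{d-1}$. If an operator $T$ is not invertible, we put $\|T^{-1}\|=\infty$.

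For large $Q$, let $V^Q:=U_n$, where $n$ is the largest index with $q_n\le Q$. After a slight decrease of $\eta$, still with $\eta>2d$, we have
\begin{equation}\label{rateQ}
\|V-V^Q\|_\infty\le\exp(-Q^\eta)\quad\text{for all large }Q.
\end{equation}

\subsection{Fibres}
Let $\Ga:=\{m:\ m\cdot x\in2\pi\Z\text{ for all }x\in\CL\}$. For a $q$-periodic potential $U$ and $k\in\C^d$, define an operator in $\ell^2(q^{-1}\Ga)$ by
\[
(H_U(k)\psi)(m):=(k+m)^2\psi(m)+\sum_{m'}\hat U(m-m')\psi(m').
\]
The convolution has norm at most $\|U\|_\infty$. We refer to the points $k+m$ as \emph{sites}. The operator $-\Delta+U$ is the direct integral of the $H_U(k)$ over $k\in\R^d/q^{-1}\Ga$, and its spectrum is the union of their spectra. If $q$ divides $\tilde q$ and $U$ is regarded as $\tilde q$-periodic, its fibre becomes
\begin{equation}\label{sum}
\bigoplus_{\theta\in\tilde q^{-1}\Ga/q^{-1}\Ga}H_U(k+\theta).
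\end{equation}

Let $T$ be $H_U(k)-\la$, or its restriction to a set of indices containing $0$. By $T^\perp$ we denote the restriction of $T$ to the non-zero indices, and by $e_0$ the basis vector at $0$. If $T^\perp$ is invertible, there is a unique pair $(f,\psi)$ with
\begin{equation}\label{pair}
T\psi=fe_0,\qquad \psi(0)=1.
\end{equation}
We call it the \emph{Schur pair} of $T$. It is analytic in $k$, and $f$ is real for real $k$. Further properties are listed in Lemma \ref{schur}.

\subsection{Parameters}
From here until the end of Section \ref{s6}, $V$ is smooth and $\la=\rho^2$ with $\rho$ sufficiently large. Fix $a$, $\eta'$ and an integer $K\ge d$ such that
\[
d<a<\frac\eta2,\qquad a+\frac\eta2<\eta'<\eta,\qquad K(a-d)>\eta+1,\qquad \frac{\eta}{2K}<\frac\eta2-a.
\]
The periods are bounded by $Q_0:=\log\rho$, $Q_1:=\rho^K$ and $Q_{j+1}:=Q_j^K$ for $j\ge1$. Put $c_1:=4(K+1)(d+2)$ and
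\[
A_0:=2,\quad C_0:=\rho^{d+2},\quad g_0:=1,\quad g_1:=\rho^{-c_1},\quad \de_0:=\rho^{-6dc_1},\quad \ep_0:=\de_0^4.
\]
For $j\ge1$ put
\[
A_j:=Q_j^a,\quad C_j:=C_*,\quad g_{j+1}:=e^{-Q_j^{\eta/2}},\quad \de_j:=e^{-Q_j^{\eta'}},\quad \ep_j:=2e^{-Q_j^\eta},
\]
where the constant $C_*$ is chosen in Section \ref{s5}. Finally, $r_j:=g_j^2$ for $j\ge0$. Taking logarithms, one checks that as $\rho\to\infty$, uniformly in $j\ge0$,
\begin{align}
C_jQ_{j+1}^d\,(Q_{j+1}g_{j+1})^{1/A_j}&=o(r_j^{d-1}),\label{P1}\\
C_jQ_{j+1}^d\,(\de_j/r_{j+1})^{1/A_j}&=o(r_{j+1}^{d-1}),\label{P2}\\
(\rho Q_{j+1})^d\log(1/\de_j)&=o(A_{j+1}).\label{P3}
\end{align}
For $j\ge1$, the first relation uses $\eta/2-a>\eta/(2K)$, the second uses $\eta'-a>\eta/2$, and the third uses $K(a-d)>\eta+1$. We also have
\begin{equation}\label{P4}
\ep_j\le\de_j^4,\qquad \de_j\le r_{j+1}^2,\qquad g_{j+1}\le\rho^{-2}g_j.
\end{equation}

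Step zero involves three more scales:
\[
D:=\rho^{1/(20d)},\qquad B:=D^{1/N_d},\qquad \Lambda:=B^{1/2}.
\]
Here $N_d\ge1$ is the constant from Lemma \ref{chain}, which depends only on $d$.

For $j\ge1$ put $V_j:=V^{Q_j}$. Let $V_0$ be the convolution of $V^{Q_0}$ with $\Lambda^d\Phi(\Lambda\,\cdot)$. Here $\Phi$ is a fixed real Schwartz function of integral one, whose Fourier transform is constant near $0$ and supported in the unit ball. Thus $\hat V_0(m)=0$ for $|m|>\Lambda$. For every $s$ we have $\|V-V_0\|_\infty\le C(s)\Lambda^{-s}+C\exp(-(\log\rho)^\eta)$. This is the only place where smoothness is used. Hence
\begin{equation}\label{approx}
\|V-V_j\|_\infty\le\ep_j/2,\qquad \|V_{j+1}-V_j\|_\infty\le\ep_j,\qquad j\ge0.
\end{equation}
Let $\Ga_j:=q^{-1}\Ga$, where $q\le Q_j$ is the period assigned to $V^{Q_j}$, and let $H_j(k):=H_{V_j}(k)$ act in $\ell^2(\Ga_j)$. Then $\Ga_j\subset\Ga_{j+1}$, the index is at most $Q_{j+1}^d$, and non-zero vectors of $\Ga_{j+1}$ have length at least $c/Q_{j+1}$.

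\section{Step zero}\label{s3}

In this section we choose a non-resonant direction and construct the first patch of the isoenergetic surface near it. Only the sites close to the initial one take part. We denote by $h(\xi)$ the restriction of $H_0(\xi)$ to $\{m\in\Ga_0:|m|\le D\}$. The size of this matrix is at most $C(Q_0D)^d\le\rho^{1/15}$.

\subsection{Resonant directions}
For $m\in\Ga_0\setminus\{0\}$, the unit vectors $\nu$ with $|\nu\cdot m|<\rho^{-1/10}$ form a set of measure at most $CQ_0\rho^{-1/10}$. Summing over $|m|\le D$ gives $o(1)$, so some unit vector lies outside all these sets. We take it as the last coordinate vector. Then
\begin{equation}\label{dir}
|m_d|\ge\rho^{-1/10}\quad\text{for }m\in\Ga_0,\ 0<|m|\le D.
\end{equation}
Put
\[
\CU_0:=\{\xi\in\C^d:\ |\xi'|<9D,\ |\xi_d-\rho|<\tfrac12\rho^{-1/5}\}.
\]

\subsection{Perturbation results}
\begin{lem}\label{zero}
For $\xi\in\pm\CU_0$ we have
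\begin{equation}\label{nonres}
|(\xi+m)^2-\la|\ge\rho^{9/10}\quad\text{for }m\in\Ga_0,\ 0<|m|\le D,
\end{equation}
and $\|((h(\xi)-\la)^\perp)^{-1}\|\le2\rho^{-9/10}$. The Schur pair $(f_0,\psi_0)$ of $h(\xi)-\la$ satisfies
\[
f_0(\xi)=\xi^2-\la+u_0(\xi),\qquad |u_0|\le C,\qquad |\nabla u_0|+\|\nabla^2u_0\|\le\rho^{-1/3}.
\]
If $\psi_0$ is extended by zero, then
\begin{equation}\label{quasi0}
\|\psi_0-e_0\|\le C\rho^{-9/10},\qquad \|(H_0(\xi)-\la)\psi_0-f_0e_0\|\le\ep_0.
\end{equation}
\end{lem}

\begin{proof}
We work in the larger domains $|\xi'|<10D$, $|\xi_d\mp\rho|<\rho^{-1/5}$. There $(\xi+m)^2-\la=2\xi_dm_d+O(\rho^{4/5})$, so \eqref{dir} gives \eqref{nonres}. The Neumann series then gives the bound for the inverse, the first estimate in \eqref{quasi0}, and $u_0=\hat V_0(0)+O(\rho^{-9/10})$. By Cauchy's estimates, the first two derivatives of $u_0$ are $O(\rho^{-9/10+2/5})$ in $\pm\CU_0$.

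The $t$-th term of the Neumann series for $\psi_0$ is supported in $|m|\le t\Lambda$ and has norm at most $(v\rho^{-9/10})^t$. Since $D/\Lambda\to\infty$, the part of $\psi_0$ in $|m|>D-\Lambda$ is smaller than any power of $\rho^{-1}$. Only this part contributes to the second expression in \eqref{quasi0}.
\end{proof}

\subsection{Isoenergetic surface}
The next lemma will be used at every level, so we introduce the notation for all levels now. Put $\phi_0:=0\in\R^{d-1}$. For $j\ge1$ we will choose real points $k_j$ with $k_j'=:\phi_j$, $|\phi_j|\le1$ and $|(k_j)_d-\rho|\le1$. We put
\[
\CU_j:=\{k\in\C^d:|k-k_j|<10r_j\}\quad(j\ge1).
\]
The \emph{patch} of level $j\ge0$ is $\Pi_j:=\{\phi\in\R^{d-1}:|\phi-\phi_j|\le r_j\}$.

\begin{lem}\label{surface}
Let $f_j=k^2-\la+u_j$ be analytic in $\CU_j$ and real at real points, with $|\nabla u_j|+\|\nabla^2u_j\|\le1/10$. Assume $f_j(k_j)=0$ if $j\ge1$, and $|u_0|\le C$ if $j=0$.

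(a) For complex $|\phi-\phi_j|<4r_j$ there is a unique zero $\ka_j(\phi)=(\phi,\ka_{j,d}(\phi))$ of $f_j$ in $\CU_j$. It is analytic, real for real $\phi$, and $|\nabla\ka_{j,d}|\le C/\rho$. Also $\ka_{0,d}=\rho+O(1/\rho)$.

(b) If $\theta\in\R^d\setminus\{0\}$ and $\ka_j(\Pi_j)+\theta\subset\CU_j$, then for all $\de>0$
\[
\meas\{\phi\in\Pi_j:\ |f_j(\ka_j(\phi)+\theta)|\le\de\}\le C\de/|\theta|.
\]
\end{lem}

\begin{proof}
(a) In the convex set $\CU_j$ we have $\partial_df_j=2\rho+O(1)$, so $f_j$ is injective in $k_d$. For the given $\phi$, the other derivatives are $O(1)$. The value of $f_j$ at $(\phi,(k_j)_d)$, or at $(\phi,\rho)$ if $j=0$, is $O(r_j)$. The claim follows from Rouch\'e's theorem and the implicit function theorem.

(b) We may assume $\de<|\theta|$. Write
\[
F(\phi):=f_j(\ka_j(\phi)+\theta)=\int_0^1\nabla f_j(\ka_j(\phi)+t\theta)\cdot\theta\,dt.
\]
If $|\theta_d|\ge|\theta|/2$, the integrand equals $2\rho\theta_d+O(D|\theta|)$. Then $|F|\ge|\theta|$ and the set is empty. Otherwise put $e:=\theta'/|\theta'|$. Then
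\[
\partial_eF\ge2|\theta'|-C\rho^{-1}|\theta|-\tfrac15|\theta|\ge|\theta|,
\]
and we integrate along the lines parallel to $e$.
\end{proof}

\section{Step zero: preparation for the induction}\label{s4}

We now show that every translate of the patch $\ka_0(\Pi_0)$ is non-resonant at most of its points. The resonant sites split into small clusters, which reduces the question to the matrices $h(\xi)$. These can be handled by differentiation.

\subsection{Clusters}
We call $\xi\in\R^d$ \emph{resonant} if $|\xi^2-\la|\le B$. Fix $k\in\R^d$. Two resonant sites of $k+\Ga_0$ belong to the same \emph{cluster} if they are joined by a chain of resonant sites with steps of length at most $B$. The next lemma is a version of a known separation lemma; see \cite[Ch.~19]{Bou} and \cite[Section 5]{KPS}.

\begin{lem}\label{chain}
There is $N_d$, depending only on $d$, such that for large $\rho$ each cluster has diameter at most $B^{N_d}/2=D/2$.
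\end{lem}

\begin{proof}
Let $L_0:=0$ and let $L_s$ be the integer part of $(B^{d+3}(L_{s-1}+1))^d$. We claim that a chain of distinct resonant sites whose steps span a space $E$ of dimension at most $s$ has at most $L_s$ steps. The case $s=d$ proves the lemma.

We argue by induction, and may assume that the chain has more than $L_{s-1}$ steps. Each of its sites $\xi$ lies in a stretch of $L_{s-1}+1$ consecutive steps. By the induction assumption, these steps span $E$. If $p$ is one of them and starts at $\tilde\xi$, then $|2\tilde\xi\cdot p+p^2|\le2B$. Therefore $|\xi\cdot p|\le CB^2(L_{s-1}+1)$.

Choose a basis of $E$ among these steps. It consists of vectors of $\Ga_0$, so it spans a parallelepiped of volume at least $cQ_0^{-d}\ge B^{-1}$. Hence the dual basis vectors have length at most $B^d$, and the projection of $\xi$ onto $E$ has length at most $CB^{d+2}(L_{s-1}+1)$. Differences of sites of the chain lie in $E$, so a bound of the same form holds for its diameter. Since $CQ_0\le B$, counting lattice points gives the claim.
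\end{proof}

\subsection{Operator restricted to clusters}
\begin{lem}\label{local}
Let $\CS\subset k+\Ga_0$ contain all sites within distance $D$ of each resonant site of $\CS$. Let $T$ be the restriction of $H_0(k)-\la$ to $\CS$. If $\|T^{-1}\|\ge1/\de$ and $\ep_0\le\de\le1$, then $\dist(\la,\sigma(h(\xi)))\le C\de$ for some resonant $\xi\in\CS$.
\end{lem}

\begin{proof}
Take $\psi$ with $\|\psi\|=1$ and $\|T\psi\|\le\de$. For $t=0,1,\dots$, let $\chi_t$ be the indicator of the sites of $\CS$ whose distance from all resonant sites of $\CS$ exceeds $t\Lambda$. Put $a_t:=\|\chi_t\psi\|$ and $a_{-1}:=1$. The potential has range $\Lambda$, so $a_t\le(\de+va_{t-1})/B$. Since $B$ and $\ep_0$ are fixed powers of $\rho$, there is $t$, independent of $\rho$, with $a_t\le a_{t-1}\le\de/2$.

The vector $\tilde\psi:=(1-\chi_t)\psi$ satisfies
\[
\|\tilde\psi\|\ge\tfrac12,\qquad \|T\tilde\psi\|\le\de+v(a_t+a_{t-1})\le C\de.
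\]
Split $\tilde\psi$ into pieces supported in the $t\Lambda$-neighbourhoods of the clusters. Since $(t+1)\Lambda<B/2$, the pieces have disjoint supports, and so do their images under $T$. Thus some non-zero piece $\psi'$ satisfies $\|T\psi'\|\le C\de\|\psi'\|$. By Lemma \ref{chain}, both $\psi'$ and $T\psi'$ are supported within distance $D$ of any site $\xi$ of the corresponding cluster.
\end{proof}

\begin{lem}\label{localmeas}
Let $\theta\in\R^d\setminus\{0\}$ and $\de>0$. Let $X(\theta,\de)$ be the set of $\phi\in\Pi_0$ for which $\xi:=\ka_0(\phi)+\theta$ is resonant and $\dist(\la,\sigma(h(\xi)))\le\de$. Then
\[
\meas X(\theta,\de)\le C\rho\,\bigl(\de/\min(1,|\theta|)\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
We may assume that $\de\le\frac12\min(1,|\theta|)$ and that the set is not empty. Then $|\theta|\le3\rho$.

Suppose first that $|\theta'|\ge4D$, and put $e:=\theta'/|\theta'|$. For $|m|\le D$, Lemma \ref{surface}(a) gives
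\[
\partial_e(\ka_0(\phi)+\theta+m)^2=2(\phi+\theta'+m')\cdot e+O(1)\ge1.
\]
The potential part of $h$ does not depend on $\phi$. So each ordered eigenvalue of $h$ increases along $e$ with slope at least one. There are fewer than $\rho$ eigenvalues, and the measure is at most $C\rho\de$.

Now let $|\theta'|<4D$. Since $\xi$ is resonant for some $\phi$, we have $\xi_d=\pm\rho+O(D^2/\rho)$ for all $\phi\in\Pi_0$, with a fixed sign. Thus $\xi\in\pm\CU_0$. By Lemmas \ref{zero} and \ref{schur}(a), the function $F(\phi):=f_0(\ka_0(\phi)+\theta)$ satisfies $|F|\le C\de$ on $X(\theta,\de)$. For the plus sign, Lemma \ref{surface}(b) finishes the proof.

For the minus sign, $\theta_d=-2\rho+O(1)$. Differentiating $f_0(\ka_0)=0$ twice gives $\partial_1^2\ka_{0,d}=-(1+o(1))/\rho$. Since
\[
F=2\ka_0\cdot\theta+\theta^2+u_0(\ka_0+\theta)-u_0(\ka_0),
\]
we obtain $\partial_1^2F=4+o(1)$. Hence $\meas\{|F|\le C\de\}\le C\de^{1/2}$.
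\end{proof}

\subsection{Bad sets}
Whenever $\ka_j$ has been constructed, we put
\begin{gather*}
\CB_j(\theta,\de):=\{\phi\in\Pi_j:\ \dist(\la,\sigma(H_j(\ka_j(\phi)+\theta)))\le\de\},\\
s_j(\theta):=\min(1,\dist(\theta,\Ga_j)).
\end{gather*}
The set $\CB_j(\theta,\de)$ depends only on $\theta$ modulo $\Ga_j$.

\begin{cor}\label{base}
For $\de\ge\ep_0$ and $\theta\in\R^d\setminus\Ga_0$ we have
\begin{gather}
\meas\CB_0(\theta,\de)\le C_0(\de/s_0(\theta))^{1/2},\label{E0}\\
\meas\{\phi\in\Pi_0:\ \|((H_0(\ka_0(\phi))-\la)^\perp)^{-1}\|\ge1/\de\}\le C_0(Q_1\de)^{1/2}.\label{E0perp}
\end{gather}
\end{cor}

\begin{proof}
We may assume $\de\le1$. By Lemma \ref{local}, the first set lies in the union of the sets $X(\theta+m,C\de)$, $m\in\Ga_0$. At most $C(\rho Q_0)^d$ of them are non-empty, and Lemma \ref{localmeas} applies to each.

For the second set, take $k=\ka_0(\phi)$ and $\CS=(k+\Ga_0)\setminus\{k\}$. By \eqref{nonres}, no resonant site of $\CS$ is within distance $D$ of $k$, so Lemma \ref{local} applies. The set therefore lies in the union of the $X(m,C\de)$ with $m\ne0$, and $|m|\ge c/Q_0$.
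\end{proof}

\section{Induction}\label{s5}

Two assertions are passed from one level to the next. The first says that the eigenvalue is isolated. The second controls all translates of the patch.

\begin{defn}
Level $j\ge1$ is \emph{constructed} if there is a real point $k_j$, with $|\phi_j|\le1$ and $|(k_j)_d-\rho|\le1$, for which the following hold.

\smallskip
{\bf Statement at level $j$.} For $k\in\CU_j$ we have $\|((H_j(k)-\la)^\perp)^{-1}\|\le1/g_j$. The Schur pair $(f_j,\psi_j)$ of $H_j(k)-\la$ satisfies $f_j(k_j)=0$ and $f_j=k^2-\la+u_j$, where
\[
|\nabla u_j|+\|\nabla^2u_j\|\le\rho^{-1/3}+\sum_{i<j}\de_i\quad\text{in }\CU_j.
\]

{\bf Estimate at level $j$.} With $\ka_j$ given by Lemma \ref{surface}, for all $\theta\in\R^d\setminus\Ga_j$ and $\de>0$,
\begin{equation}\label{Ej}
\meas\CB_j(\theta,\de)\le C_j(\de/s_j(\theta))^{1/A_j}.
\end{equation}
\end{defn}

Level $0$ was constructed in Sections \ref{s3} and \ref{s4}. There \eqref{Ej} is \eqref{E0}, and we will need it only for $\de\ge\ep_0$.

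\begin{thm}\label{ind}
Let $\rho$ be large and $j\ge0$. If the levels up to $j$ are constructed, then so is level $j+1$. Moreover, $\Pi_{j+1}\subset\Pi_j$, $\CU_{j+1}\subset\CU_j$, and
\begin{equation}\label{close}
|f_{j+1}-f_j|+\|\psi_{j+1}-\psi_j\|\le\de_j^3\quad\text{in }\CU_{j+1}.
\end{equation}
\end{thm}

\begin{proof}
We write $g:=g_{j+1}$, $r:=r_{j+1}=g^2$, $Q:=Q_{j+1}$ and $A:=A_{j+1}$.

\emph{Part I: the Statement.} Remove from $\Pi_j$ the sets $\CB_j(\theta,2g)$ with $\theta\in\Ga_{j+1}\setminus\Ga_j$. There are at most $Q^d$ distinct sets, and $s_j(\theta)\ge c/Q$ for each. If $j=0$, also remove the set in \eqref{E0perp} with $\de=2g$. By \eqref{Ej} and \eqref{P1}, the removed measure is $o(r_j^{d-1})$. So there is a remaining point $\phi_{j+1}$ with $|\phi_{j+1}-\phi_j|\le r_j/2$. In particular, $\Pi_{j+1}\subset\Pi_j$. Put $k_*:=\ka_j(\phi_{j+1})$.

Regard $V_j$ as having the period of $V_{j+1}$. By \eqref{sum}, its fibre at $k_*$, with $\la$ subtracted and the index $0$ removed, is
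\[
(H_j(k_*)-\la)^\perp\oplus\bigoplus_{\theta\ne0}(H_j(k_*+\theta)-\la).
\]
Its inverse has norm at most $1/(2g)$. For the first summand this follows from the Statement at level $j$, or from the choice of $\phi_1$ if $j=0$. By \eqref{approx}, \eqref{P4} and Lemma \ref{schur}(c),
\[
\|((H_{j+1}(k)-\la)^\perp)^{-1}\|\le1/g\quad\text{for complex }|k-k_*|<20r.
\]
This ball lies in $\CU_j$. On it, extending $\psi_j$ by zero, we have
\[
\|(H_{j+1}(k)-\la)\psi_j-f_je_0\|\le C\ep_j/g_j.
\]
This follows from Lemma \ref{schur}(a), or from \eqref{quasi0} if $j=0$. By Lemma \ref{schur}(b), the left-hand side of \eqref{close} is at most $C\ep_j/r\le\de_j^3$ on the ball.

By Cauchy's estimates, the first two derivatives of $f_{j+1}-f_j$ have total size at most $C\de_j^3r^{-2}\le\de_j$ in $|k-k_*|<11r$. In particular, $\partial_df_{j+1}\ge\rho$ at real points of this ball. So $f_{j+1}$ has a real zero $k_{j+1}$ with $k_{j+1}'=\phi_{j+1}$ and $|k_{j+1}-k_*|\le\de_j^3$. This proves the Statement at level $j+1$. The same argument, applied to other $\phi$, gives
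\begin{equation}\label{surfclose}
|\ka_{j+1}-\ka_j|\le\de_j^3\quad\text{on }\Pi_{j+1}.
\end{equation}

\emph{Part II: the Estimate.} Let $\theta\notin\Ga_{j+1}$. We may assume that $|\theta|=\dist(\theta,\Ga_{j+1})$ and $\de<1$.

(a) \emph{Short translations:} $|\theta|\le r$. By \eqref{P3} and \eqref{P4} we have $r^{3/A}\ge1/2$. So \eqref{Ej} is trivial for $\de>r^3|\theta|$, provided $C_*$ is large.

Let $\de\le r^3|\theta|$. The points $\ka_{j+1}(\phi)+\theta$, $\phi\in\Pi_{j+1}$, lie in $\CU_{j+1}$. By Lemma \ref{schur}(a), on $\CB_{j+1}(\theta,\de)$ we have $|f_{j+1}(\ka_{j+1}(\phi)+\theta)|\le C\de/r$. Lemma \ref{surface}(b) now gives
\[
\meas\CB_{j+1}(\theta,\de)\le\frac{C\de}{r|\theta|}\le C\Bigl(\frac{\de}{|\theta|}\Bigr)^{2/3}\le C\Bigl(\frac{\de}{|\theta|}\Bigr)^{1/A}.
\]

(b) \emph{All other translations:} $|\theta|>r$. For every $\tilde\theta\in\Ga_{j+1}$ we have $s_j(\theta+\tilde\theta)>r$. By the Estimate at level $j$ and \eqref{P2}, the union of the sets $\CB_j(\theta+\tilde\theta,2\de_j)$ has measure $o(r^{d-1})$. Hence it misses some point $\phi_*\in\Pi_{j+1}$. Using \eqref{sum}, \eqref{approx}, \eqref{surfclose} and Lemma \ref{schur}(c), we get
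\[
\|(H_{j+1}(\ka_{j+1}(\phi_*)+\theta)-\la)^{-1}\|\le1/\de_j.
\]

We apply Lemma \ref{cartan} to
\[
T(z):=H_{j+1}(\ka_{j+1}(\phi_{j+1}+rz)+\theta)-\la,\qquad z\in\C^{d-1},\ |z|<4,
\]
with $z_*=(\phi_*-\phi_{j+1})/r$. If $|k_{j+1}+\theta+m|>2\rho$, the corresponding diagonal entry of the kinetic part has modulus at least $\rho^2$ for all $z$. There are $M\le C(\rho Q)^d$ other entries, and they are bounded by $C\rho^2\le1/\de_j$. The lemma and \eqref{P3} give
\[
\meas\CB_{j+1}(\theta,\de)\le C\de^{\,c/(M\log(1/\de_j))}\le C\de^{1/A}.
\]

The constants in (a) and (b) do not depend on $j$, $\rho$ or $C_*$. We take $C_*$ larger than all of them, and then choose $\rho$ large.
\end{proof}

\begin{rem}
The Estimate at level $j$ is used twice, with thresholds $2g_{j+1}$ and $2\de_j$. The second threshold must be much smaller than the first, because the bad set has to be smaller than the \emph{next} patch. The enlarged cubes of \cite{KPS} serve a similar purpose.
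\end{rem}

\section{Completion of the proof of Theorem \ref{main1}}\label{s6}

\subsection{The semi-axis}
Theorem \ref{ind} constructs all levels for every $\la=\rho^2\ge\la_*$. For $j\ge1$ we have $f_j(k_j)=0$. By \eqref{pair}, $\la$ is an eigenvalue of $H_j(k_j)$, so it belongs to the spectrum of $-\Delta+V_j$. By \eqref{approx}, $\dist(\la,\sigma(H))\le\ep_j\to0$. Thus $[\la_*,+\infty)\subset\sigma(H)$.

\subsection{Generalized eigenfunctions}
The points $k_j$ converge to a real point $k$. Since $|k_{j+1}-k_j|\le2r_j$ for $j\ge1$, this point lies in every $\CU_j$, and $|f_j(k)|\le C\rho r_j\to0$. Evaluate the Schur pairs at $k$ and put
\[
y_j(x):=\sum_{m\in\Ga_j}\psi_j(m)e^{i(k+m)\cdot x}.
\]
For $j\ge1$ we have $(-\Delta+V_j-\la)y_j=f_j(k)e^{ik\cdot x}$. By \eqref{quasi0}, the same holds for $j=0$ up to an error of supremum norm at most $\rho\ep_0$, because fewer than $\rho$ sites are involved. Also, \eqref{quasi0} and the Cauchy-Schwarz inequality give $\|y_0-e^{ik\cdot x}\|_\infty\le\rho^{-4/5}$.

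Suppose $\|y_j\|_\infty\le2$, and put $w_j:=y_{j+1}-y_j$. By \eqref{close} and \eqref{approx},
\[
\|(-\Delta+V_{j+1}-\la)w_j\|_\infty\le C\de_j^3.
\]
By \eqref{close} and Parseval's identity, the $L^2$ norm of $w_j$ on any ball of radius $1/\rho$ is at most $CQ_{j+1}^{d/2}\de_j^3$. The interior elliptic estimate \cite[Theorem 8.17]{GT}, rescaled to such balls, gives
\[
\|w_j\|_\infty\le C(\rho Q_{j+1})^{d/2}\de_j^3\le\de_j.
\]
By induction, $\|y_j\|_\infty\le2$ for all $j$. So $y_j$ converges uniformly to a function $u$ with $\|u-e^{ik\cdot x}\|_\infty\le2\rho^{-4/5}\le\la^{-1/3}$. Each $e^{-ik\cdot x}y_j$ is periodic, and $(-\Delta+V-\la)y_j\to0$ uniformly. Theorem \ref{main1} is proved.

\section{Proof of absolute continuity of the spectrum}\label{s7}

In this section $V$ is only assumed to be bounded. Fix $F\in C_0^\infty(\R^d)$ and a non-negative $\zeta\in C_0^\infty(\R)$. Constants may now depend on $F$ and $\zeta$. Let $\mu$ be the spectral measure of $H$ associated with $F$. Since $F$ and $\zeta$ are arbitrary, it is enough to prove that $\zeta\mu$ is absolutely continuous. We do this by showing that its mollifications converge in $L^1$.

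\subsection{Resonant sets on lines}
Let $e$ be a unit vector parallel to a non-zero vector of $\CL$.

\begin{lem}\label{thomas}
Let $U$ be $q$-periodic, with $q\le Q$, $Q$ large and $\|U\|_\infty\le v$. Let $E$ lie in a fixed bounded interval. Then for all $k_0\in\R^d$ and $\de>0$,
\[
\meas\{t\in[-1,1]:\ \dist(E,\sigma(H_U(k_0+te)))\le\de\}\le CQ\,\de^{\,c/(Q^{2d}\log Q)}.
\]
\end{lem}

\begin{proof}
The numbers $(k_0+m)\cdot e$, $m\in q^{-1}\Ga$, lie in an arithmetic progression whose step is between $c/Q$ and $C$. Following \cite{Th}, choose $x\in[0,C]$ with $|(k_0+m)\cdot e+x|\ge c/Q$ for all $m$. Put $t_*:=x+iy$, where $y$ is a large multiple of $Q$. Then
\[
|\operatorname{Im}(k_0+m+t_*e)^2|=2y\,|(k_0+m)\cdot e+x|\ge2v+1.
\]
Hence $\|(H_U(k_0+t_*e)-E)^{-1}\|\le1$.

Let $Y:=|t_*|\le CQ$ and $T(z):=H_U(k_0+Yze)-E$ for $|z|<4$. If $|k_0+m|>20Y$, the corresponding entry of the kinetic part has modulus at least $Y^2$. There are at most $CQ^{2d}$ other entries, and they are bounded by $CQ^2$. Now apply Lemma \ref{cartan} with $z_*=t_*/Y$.
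\end{proof}

\subsection{Mollified spectral measures}
Fix $\beta$ with $2d<\beta<\eta$. Let $\vartheta\ge0$ be smooth, supported in $[-1,1]$ and of integral one, and put $\vartheta_\de:=\de^{-1}\vartheta(\cdot/\de)$. For an integer $Q$ put $\de(Q):=\exp(-Q^\beta)$. For a finite measure $\nu$ define
\[
\GD_Q(\nu):=\|(\zeta\nu)*\vartheta_{\de(Q)}-(\zeta\nu)*\vartheta_{\de(Q+1)}\|_{L^1(\R)}.
\]
This is a seminorm in $\nu$.

Let $\nu,\tilde\nu$ be the spectral measures of self-adjoint operators $T,\tilde T$ associated with vectors $u,\tilde u$ of norm at most $CQ^d$. We claim that for large $Q$
\begin{equation}\label{stab}
\|T-\tilde T\|+\|u-\tilde u\|\le2e^{-Q^\eta}\quad\Longrightarrow\quad\GD_Q(\nu-\tilde\nu)\le e^{-Q^\eta/2}.
\end{equation}
Indeed, $(\zeta\nu)*\vartheta_\de(E)=\langle G(T)u,u\rangle$ with $G:=\zeta\,\vartheta_\de(E-\cdot)$. This vanishes for $E$ outside a fixed bounded interval. We have $\int(1+|t|)|\hat G(t)|\,dt\le C\de^{-4}$ and $\|e^{itT}-e^{it\tilde T}\|\le|t|\,\|T-\tilde T\|$. Since $\beta<\eta$, the claim follows.

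\begin{thm}\label{modulus}
There is $\gamma>0$ with the following property. Let $Q$ be large, let $U$ be $q$-periodic with $q\le Q$ and $\|U\|_\infty\le v$, and let $\mu_U$ be the spectral measure of $-\Delta+U$ associated with $F$. Then $\GD_Q(\mu_U)\le\exp(-Q^\gamma)$.
\end{thm}

\begin{proof}
\emph{Reduction to segments.} We have $\mu_U=\int\mu_k\,dk$, where the integral is over a fundamental parallelepiped of $q^{-1}\Ga$. Here $\mu_k$ is the spectral measure of $H_U(k)$ associated with $F_k:=(\hat F(k+m))_m$. This vector is analytic in $k$, and $\|F_k\|\le CQ^{d/2}$ for $|\operatorname{Im}k|\le1$.

Put $r:=Q^{-2d-1}$. Each line parallel to $e$ meets the parallelepiped in at most $CQ^{2d+1}$ segments of the form $k_0+Je$, with $J\subset[-r,r]$ an interval. By Fubini's theorem, it suffices to prove a bound of the stated form for
\[
\nu:=\int_J\mu_{k_0+te}\,dt,
\]
uniformly in $k_0$ and $J$.

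\emph{Reduction to matrices.} Let $E_0>0$ be an upper bound for the support of $\zeta$. By the min-max principle, $H_U(k_0)$ has at most $CQ^d$ eigenvalues below $E_0+3$. So some $E_1\in[E_0+1,E_0+2]$ is at distance at least $cQ^{-d}$ from its spectrum.

Let $P(t)$ be the Riesz projection of $H_U(k_0+te)$ for the circle with diameter $[-v-1,E_1]$. By the Neumann series, $P(t)$ is analytic for complex $|t|\le2r$, and there
\[
\|P(t)-P(0)\|\le CQ^{2d}r\le C/Q,\qquad \|H_U(k_0+te)P(t)\|\le CQ^d.
\]
Write $P=P(t)$ and $P_0=P(0)$, and put
\[
\Omega(t):=\bigl(PP_0+(1-P)(1-P_0)\bigr)\bigl(1-(P-P_0)^2\bigr)^{-1/2}.
\]
This operator is analytic, close to the identity, and unitary for real $t$. It satisfies $\Omega P_0=P\Omega$; see \cite[I.4.6, I.6.8]{Ka}. On the range of $P_0$, which has dimension $M\le CQ^d$, define
\[
T(t):=\Omega^{-1}H_U(k_0+te)P\,\Omega,\qquad u(t):=P_0\Omega^{-1}F_{k_0+te}.
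\]
For real $t$ the matrix $T(t)$ is Hermitian, and its eigenvalues are those of $H_U(k_0+te)$ below $E_1$. Its spectral measure associated with $u(t)$ agrees with $\mu_{k_0+te}$ on the support of $\zeta$.

\emph{Reduction to polynomials.} Let $\tilde T,\tilde u$ be the Taylor polynomials of $T,u$ at $0$ of degree $N:=\lceil2Q^\eta\rceil$. For $t\in J$, the matrix $\tilde T(t)$ is Hermitian, and both errors are at most $CQ^d2^{-N}\le e^{-Q^\eta}$. Let $\tilde\nu$ be the integral over $J$ of the spectral measures of $\tilde T(t)$ associated with $\tilde u(t)$. By \eqref{stab}, it remains to estimate $\GD_Q(\tilde\nu)$.

Put $\de:=\de(Q)$, and let $I$ be a closed interval of length at most $\de$. If $\tilde T(t)$ has an eigenvalue in $I$, then $H_U(k_0+te)$ has one within $2\de$ of the midpoint of $I$. By Lemma \ref{thomas},
\[
\tilde\nu(I)\le CQ^{d+1}\exp(-cQ^{\beta-2d}/\log Q).
\]
Let $\tau_s$ denote translation by $s$. For $|s|\le\de$, Lemma \ref{bezout} bounds the total variation norm $\|\tau_s\tilde\nu-\tilde\nu\|$ by the same quantity times a fixed power of $Q$. Finally,
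\[
\GD_Q(\tilde\nu)\le2\sup_{|s|\le\de}\|\tau_s(\zeta\tilde\nu)-\zeta\tilde\nu\|\le C\sup_{|s|\le\de}\|\tau_s\tilde\nu-\tilde\nu\|+CQ^d\de.
\]
The theorem follows with any $\gamma<\beta-2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Theorem \ref{modulus} to $U=V^Q$. By \eqref{rateQ} and \eqref{stab},
\[
\GD_Q(\mu)\le\exp(-Q^\gamma)+\exp(-Q^\eta/2)
\]
for all large integers $Q$. These numbers are summable, so the functions $(\zeta\mu)*\vartheta_{\de(Q)}$ converge in $L^1(\R)$. They also converge weakly to $\zeta\mu$. Hence $\zeta\mu$ is absolutely continuous.
\end{proof}

\section{Appendices}\label{s8}

\subsection{Appendix 1. Schur complements}
The following facts are standard. Here $T$ and $(f,\psi)$ are as in \eqref{pair}, $\la=\rho^2\ge1$, and $0<g\le1$.

\begin{lem}\label{schur}
(a) Suppose $\|(T^\perp)^{-1}\|\le1/g$. Then $\|\psi\|\le C/g$. If in addition $\|T^{-1}\|\ge1/\de$ with $\de\le g/2$, then $|f|\le C\de/g^2$.

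(b) Suppose $\|(T^\perp)^{-1}\|\le1/g$. If $\psi'(0)=1$ and $\|T\psi'-f'e_0\|\le\ep$, then $|f-f'|+\|\psi-\psi'\|\le C\ep/g$.

(c) Let $k$ be real, and let $S$ be $H_U(k)-\la$ or $(H_U(k)-\la)^\perp$. Suppose $\|S^{-1}\|\le1/g$. Change $k$ by a complex vector of length at most $cg/\rho$, and $U$ by a potential of norm at most $cg$. Then the new operator has an inverse of norm at most $2/g$.
\end{lem}

\begin{proof}
Let $b$ and $b'$ be the column and the row of $T$ at the index $0$, without the diagonal entry. Their norms are at most $v$. Then $\psi=e_0-(T^\perp)^{-1}b$. If $f\ne0$, then
\[
T^{-1}=(0\oplus(T^\perp)^{-1})+f^{-1}\psi\otimes\bigl(e_0-b'(T^\perp)^{-1}\bigr).
\]
This proves (a).

In (b), the vector $\psi'-\psi$ vanishes at $0$ and $\|T^\perp(\psi'-\psi)\|\le\ep$. This bounds $\psi'-\psi$. The equation at the index $0$ then bounds $f'-f$.

In (c), we have $\||k+m|^2S^{-1}\|\le C\rho^2/g$ and $|k+m|\le\rho+|k+m|^2/\rho$. Hence $\||k+m|S^{-1}\|\le C\rho/g$, and the Neumann series converges.
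\end{proof}

\subsection{Appendix 2. Cartan's lemma}
The next lemma is a simple form of the matrix Cartan estimate; compare \cite[Ch.~14]{Bou} and the last appendix of \cite{KPS}.

\begin{lem}\label{cartan}
Let $T(z)=\operatorname{diag}(t_m(z))+W$, where $\|W\|\le v$ and the $t_m$ are analytic in the ball $|z|<4$ of $\C^n$. Let $M\ge1$ and $R\ge2$. Suppose that at most $M$ entries $t_m$ are singled out and bounded by $R$ in this ball, and that all the others have modulus at least $2v+1$ there. Suppose also that $\|T(z_*)^{-1}\|\le R$ at some point with $|z_*|\le1$, which is real if $n>1$. Then for all $\de>0$
\[
\meas\{x\in\R^n:\ |x|\le1,\ \|T(x)^{-1}\|\ge1/\de\}\le C\de^{\,c/(M\log R)},
\]
where $C,c$ depend only on $n$ and $v$.
\end{lem}

\begin{proof}
We may assume that $\de$ is smaller than a fixed constant. The block of $T$ with large entries has an analytic inverse of norm at most $1$. Let $S(z)$ be the Schur complement of this block. Then $\|S\|\le CR$, the matrix $S^{-1}$ is a block of $T^{-1}$, and $\|T^{-1}\|\le C(1+\|S^{-1}\|)$.

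So, with $L:=CM\log R$, the function $G:=\det S$ satisfies $|G|\le e^L$ and $|G(z_*)|\ge e^{-L}$. On the set in question, $|G|\le\de e^L$. If $n>1$, we restrict $G$ to the real lines through $z_*$ and use polar coordinates. In all cases it remains to prove the following. If $G$ is analytic in the disc $|t|<3$, $|G|\le e^L$, and $|G(t_*)|\ge e^{-L}$ for some $|t_*|\le1$, then
\[
\meas\{t\in[-2,2]:|G(t)|\le y\}\le Cy^{c/L}.
\]

By Jensen's formula, $G$ has $l\le CL$ zeros in $|t|\le5/2$. Write $G=pG_1$, where $p$ is the monic polynomial with these zeros. The maximum principle on $|t|\le11/4$ gives $|G_1|\le e^{CL}$ there, and $|G_1(t_*)|\ge e^{-CL}$. By Harnack's inequality, $|G_1|\ge e^{-CL}$ for $|t|\le2$.

We may assume $ye^{CL}<1$, and the set is then empty if $l=0$. Otherwise, by Cartan's estimate for polynomials \cite[Lecture 11]{Le}, the set $\{|p|\le ye^{CL}\}$ is covered by discs of total radius at most $C(ye^{CL})^{1/l}\le Cy^{c/L}$.
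\end{proof}

\subsection{Appendix 3. Polynomial families of matrices}
\begin{lem}\label{bezout}
Let $T(t)$ be an $M\times M$ matrix, Hermitian for real $t$, and let $u(t)$ be a vector. Suppose that both are polynomials in $t$ of degree at most $N\ge1$. Let $\nu_t$ be the spectral measure of $T(t)$ associated with $u(t)$, and let $\nu:=\int_J\nu_t\,dt$ for a bounded interval $J$. Then for $s\in\R$
\[
\|\tau_s\nu-\nu\|\le CM^3N^2\sup_I\nu(I),
\]
where the supremum is over closed intervals of length $|s|$ and $C$ is absolute.
\end{lem}

\begin{proof}
Assume $u\not\equiv0$. For real $t$, write $\langle(z-T(t))^{-1}u(t),u(t)\rangle=p(t,z)/a(t,z)$ with coprime $p,a\in\R[t,z]$. The polynomial $a$ divides $\det(z-T(t))$, so we may take it monic in $z$. Both degrees are at most $n:=(M+2)N$.

The resultant of $p$ and $a$ with respect to $z$ has at most $n^2$ zeros. Remove them from $J$. For the remaining $t$, the roots of $a(t,\cdot)$ are the poles of the resolvent, so they are real and simple, and $p\ne0$ there. On each remaining interval they form at most $M$ analytic branches $z_i(t)$, and
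\[
\nu_t=\sum_i\Bigl|\frac{p}{a_z}(t,z_i(t))\Bigr|\,\de_{z_i(t)},\qquad z_i'=-\frac{a_t}{a_z}.
\]
Here subscripts $t,z$ denote partial derivatives and $\de_z$ is the unit mass at $z$.

Put
\[
b:=a_z(p_ta_t-pa_{tt})-a_t(p_za_t-pa_{tz}).
\]
By B\'ezout's theorem, the irreducible factors of $a$ that do not divide $b$ have at most $3n^2$ common zeros with $b$ in total. The same holds with $a_t$ in place of $b$. Remove the $t$-coordinates of all these points as well. This leaves at most $Cn^2$ intervals. On each of them, along each branch, each of $a_t$ and $b$ vanishes either identically or nowhere.

If $a_t$ vanishes identically on a branch, then $z_i$ is constant and the branch contributes a point mass to $\nu$. Otherwise $z_i$ is strictly monotone, and the branch contributes a measure on an interval, with density $|p/a_t|$. The derivative of $p/a_t$ along the tangent vector $(a_z,-a_t)$ equals $b/a_t^2$, so this density is monotone.

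Thus $\nu$ is a sum of at most $CMn^2$ positive measures $\nu'$, each of which is a point mass or has a monotone density on an interval. It suffices to check that $\|\tau_s\nu'-\nu'\|\le2\sup_I\nu'(I)$. This is clear for a point mass. For a monotone density, the superlevel sets are intervals $J_y$, $y>0$, with a common endpoint. Let $I$ be the interval of length $|s|$ that starts at this endpoint and goes in the same direction. Then
\[
\|\tau_s\nu'-\nu'\|\le\int_0^\infty2\min(|s|,|J_y|)\,dy=2\nu'(I).\qedhere
\]
\end{proof}

\subsection*{Notation Index}
\begin{center}
\begin{tabular}{|c|l|c|}
\hline
Notation & Meaning & Defined in\\
\hline
$V^Q$ & approximation of period at most $Q$ & \eqref{rateQ}\\
$V_j,\ \Ga_j,\ H_j(k)$ & potential, lattice and fibre at level $j$ & Section \ref{s2}\\
$T^\perp,\ (f,\psi)$ & restriction to $m\ne0$, Schur pair & \eqref{pair}\\
$g_j,\ r_j$ & isolation distance, size of the patch & Section \ref{s2}\\
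$\de_j,\ \ep_j$ & second threshold, approximation error & Section \ref{s2}\\
$\Lambda,\ B,\ D$ & scales of step zero & Section \ref{s2}\\
$h(\xi)$ & fibre restricted to $|m|\le D$ & Section \ref{s3}\\
$\CU_j,\ \Pi_j,\ \ka_j$ & domain, patch, isoenergetic surface & Section \ref{s3}\\
$\CB_j(\theta,\de)$ & bad set of the translate by $\theta$ & Section \ref{s4}\\
$\GD_Q$ & distance between two mollifications & Section \ref{s7}\\
\hline
\end{tabular}
\end{center}

\end{document}
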